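# The distance exponent for Liouville first passage percolation at low temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first passage percolation on $\mathbb Z^2$ with vertex weights $e^{\xi h}$, where $h$ is a discrete Gaussian free field. Distances at scale $N$ grow as $N^{\xi Q(\xi)+o(1)}$, and $Q$ is known explicitly for only one value of $\xi$. We prove that $\xi^2Q(\xi)\to\pi/3$ as $\xi\to\infty$. The best published bounds in this regime were $c\xi^{-1}e^{-C\xi}\le Q(\xi)\le\xi^{-1}$. The proof replaces the weights along a path by block maxima, refines the blocks a few scales at a time, and computes the cost of each refinement.

## 1 Introduction

For $N=2^n$, let $h$ be the Gaussian free field (GFF) on $[-N,N]^2\cap\mathbb Z^2$ with zero boundary values. Its covariance is $\pi/2$ times the Green function of simple random walk. For $\xi>0$, the Liouville first passage percolation (LFPP) distance is
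$$D_N=\min_P\sum_{v\in P}e^{\xi h(v)},$$
where $P$ ranges over paths crossing the square annulus with radii $N/2$ and $N/\sqrt2$. By [DG1, Lemma 2.11] (see [DGS, Section 1.2]), there is a number $Q(\xi)$ such that
$$\frac{\log D_N}{\log N}\to\xi Q(\xi)\quad\text{in probability.}\tag{1.1}$$

The continuum version of LFPP converges to the Liouville quantum gravity metric with matter central charge $\mathbf c_M=25-6Q(\xi)^2$ [DG2]. Determining $Q$ is a central problem in this area, and the only known value is $Q(1/\sqrt6)=5/\sqrt6$. Bounds for general $\xi$ were proved in [GP] and recently improved in the subcritical phase in [CC].

For large $\xi$, Ang [A] showed that $Q\le1/\xi$. Ding, Gwynne and Sepúlveda [DGS] showed that $Q\ge c\xi^{-1}e^{-C\xi}$. Kavvadias [Kav] proved tightness of the rescaled metrics as $\xi\to\infty$. We determine the asymptotics of $Q$.

**Theorem 1.1.** $\displaystyle\lim_{\xi\to\infty}\xi^2Q(\xi)=\frac\pi3$.

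**Remark 1.2.** Equivalently, $25-\mathbf c_M\sim\frac{2\pi^2}3\xi^{-4}$. Also, the exponent $\lambda=1-\xi Q$ of [GP] satisfies $1-\lambda\sim\pi/(3\xi)$.

**Remark 1.3.** Ding and Zhang [DZ] constructed log-correlated fields for which every macroscopic path has $N^{1-\delta}$ vertices of height at least $-4\delta\log N$. The GFF is very different. Taking $\xi=\sqrt{\pi/(3\delta)}$ gives a crossing with at most $N^{(2\sqrt{\pi/3}+o(1))\sqrt\delta}$ vertices of height at least $-\delta\log N$, where $o(1)$ refers to $\delta\to0$.

Here is the heuristic. When $\xi=\infty$, a path pays only for its highest point, and the optimal height is of order one. For finite $\xi$, a second bottleneck in series, lower by $x/\xi$, multiplies the cost by $1+e^{-x}$. Such bottlenecks turn out to occur at rate $4/\pi$ per unit of height and per unit of logarithmic distance. This suggests
$$Q(\xi)\approx\frac4{\pi\xi^2}\int_0^\infty\log(1+e^{-x})\,dx=\frac{\pi}{3\xi^2}.$$

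Our proof resembles that of [DZ] in that we resolve a path into nested blocks, replace the field by block maxima, and treat the scales separately. In [DZ] the scales of the field are widely separated, so a union bound suffices. Here the separation comes from taking $\xi$ large, and we compute the contribution of each group of scales.

We use the metric graph methods of [L, LW, ALS], the restriction property of Brownian excursions [V, W], and Makarov's estimate [P]. Lemma 3.2 follows the pattern of Kesten's arm separation argument [Kes]. The constant $\zeta(2)$ arises for a similar reason in hierarchical min-plus models [AC].

**Organization.** Section 2 contains preliminary lemmas. Section 3 deduces Theorem 1.1 from a one-step estimate, Proposition 3.1. Section 4 reduces that estimate to the intensity of pairs of bottlenecks, which is computed in Section 5.

**Notation convention.** We extend $h$ to the metric graph by Brownian bridges, and paths include their edges. We write $|x|$ for the $\ell_\infty$-norm, $B(x,u)$ for a closed box, and
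$$\phi_{x,u}=\min\{1,(2-|\cdot-x|/u)_+\}.$$
The Cameron–Martin form is $(f,g)_\nabla=\frac1{2\pi}\int f'g'$, with norm $\|\cdot\|$. Thus $\|\phi_{x,u}\|\asymp1$.

We fix a small $\delta>0$, then take $\xi$ large, and then take all lattice scales large depending on $\xi$. Constants $c$ in exponents may depend on $\delta$. An event is *overwhelmingly likely* if it fails with probability $O(\xi^{-A})$ for every $A$. We omit the resulting error terms.

## 2 Preliminary lemmas

### 2.1 Circuits

Let $\mathcal F_{x,u}$ be generated by the field outside the interior of $B(x,u)$. Let $H^{x,u}$ be the harmonic extension into this box, and let $O(x,u)$ be its oscillation on $B(x,u/2)$. With $\mathcal C$ ranging over circuits around $x$ in $\{u\le|\cdot-x|\le2u\}$, put
$$M^-=\min_{\mathcal C}\max_{\mathcal C}h,\qquad M^+=\max_{\mathcal C}\min_{\mathcal C}h,$$
$$Y(x,u)=O(x,u)+(M^--M^+)_++|(h,\phi_{x,2u})_\nabla|.$$

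**Lemma 2.1.** (a) If $h$ has zero boundary values on $B(x,\kappa u)$, with $\kappa\ge4$ fixed, then $\mathbb P(M^->t)=\mathbb P(M^+<-t)\le e^{-ct^2}$.

(b) There is a constant $\lambda$ such that $\mathbb E[e^{2Y(x,u)}\mid\mathcal F_{x,\lambda u}]\le Ce^{O(x,\lambda u)}$.

*Proof.* Part (a) is proved as in [DGS, Proposition 2.1]. By [ALS, Proposition 2.4], $h\ge-t$ along a Poisson process of boundary excursions of intensity $ct^2$. The excursions containing a suitable circuit have mass at least $c$.

For a zero-boundary field in $B(x,\lambda u)$, all three terms of $Y$ have Gaussian tails. For the first term, use [BDZ, Lemma 3.10] and the Fernique and Borell inequalities. Adding a harmonic function $H$ increases $Y$ by at most $2\operatorname{osc}_{B(x,2u)}H$. For $H=H^{x,\lambda u}$ this is at most $CO(x,\lambda u)/\lambda$. Take $\lambda$ large. ∎

### 2.2 Sign clusters

In a metric graph domain $\Omega$, normalize the excursion measure so that excursions between distinct boundary points $x,y$ have mass $-(\omega_x,\omega_y)_\nabla$. Here $\omega$ denotes harmonic measure. The continuum analogue in the half-plane has kernel $1/(2\pi^2(x-y)^2)$.

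For boundary data $f,u$, let $\langle f,u\rangle$ be the mass of excursions weighted by $f$ at the start and $u$ at the end. Let $\Delta_K(u)$ be the mass, weighted by $u$ at both ends, of those that hit $K$. Equivalently, $\Delta_K(u)$ is the increase in energy of the harmonic extension of $u$ when it is forced to vanish on $K$.

Excursions crossing an annulus with radii $\rho$ and $\rho'\ge2\rho$ have mass at most $C$. If a connected part of $\Omega^c$ crosses the annulus, Beurling's estimate improves this to $C(\rho/\rho')^{1/2}$.

We use the strong Markov property [L] throughout. The identities in the next lemma go back to [LW].

**Lemma 2.2.** Let $f,u\ge0$ have disjoint supports. Let $K$ be the closure of the positive clusters of $\operatorname{supp}f$, and let $\mathbb P_f$ denote the law with boundary data $f$.

(a) Under $\mathbb P_{f+u}$, the set $K$ reaches $\operatorname{supp}u$ with probability $1-e^{-2\langle f,u\rangle}$.

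(b) $\mathbb E_fe^{-\Delta_K(u)/2}=e^{-\langle f,u\rangle}$. The laws of $K$ under $\mathbb P_{f\pm u}$ and $\mathbb P_f$ differ by at most $2\langle f,u\rangle$ in total variation.

(c) Consider an annulus of sufficiently large fixed aspect ratio that is crossed by a connected part of $\Omega^c$. Let $\psi$ be a cutoff function of bounded energy, equal to $1$ on the annulus and to $0$ on $\operatorname{supp}f$. Then $\mathbb P_f(K\text{ crosses the annulus})\le C\langle f,\psi\rangle$.

*Proof.* On the event that $K$ avoids $\operatorname{supp}u$, the Cameron–Martin formula shows that the law of $K$ under $\mathbb P_{f\pm u}$ has density
$$\exp\big(\mp\langle f,u\rangle-\Delta_K(u)/2\big)$$
with respect to its law under $\mathbb P_f$. The event is certain under $\mathbb P_{f-u}$. This gives (a) and (b).

If $K$ crosses the annulus in (c), each concentric square of radius $j$ in it meets both $K$ and $\Omega^c$. That square contributes energy at least $c/j$. Hence $\Delta_K(\psi)\ge1$, and (b) applies. ∎

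### 2.3 Arms

Fix a level $b$ and put $g=h-b$. Call $V=B(x,\rho)$ *tame* if $|H^{x,\rho}-b|\le(\log\xi)^C$ on $B(x,7\rho/8)$. In a tame box, interior sub-boxes of radius at least $\rho/\xi$ are overwhelmingly likely to be tame, with a larger $C$. We use only boundedly many such nestings.

In this subsection we condition on $\mathcal F_{x,\rho}$ and assume that $V$ is tame. Clusters are sign clusters of $g$ in $V$.

**Lemma 2.3.** Let $\mathcal A$ be a stopping set connected to $\partial V$. Let $B(y,u)\subset B(x,7\rho/8)$ with $u\ge\rho/\xi$, and suppose that $g=0$ on $\partial\mathcal A\cap B(y,u)$. Then, with overwhelming probability, the harmonic extension $H$ of $g$ off $\mathcal A$ satisfies $|H|\le(\log\xi)^C$ on $B(y,0.9u)\setminus\mathcal A$.

*Proof.* Let $m_j$ be the largest absolute value of a harmonic average of $g$ over the boundary of a box of radius $2^{-j}u$ in $B(y,u)$. Gaussian estimates give $\|m_j\|_{L^q}\le C(j+q+(\log\xi)^C)$. At points farther than $2^{-j}u$ from $\mathcal A$ and from $\partial B(y,u)$, we have $|H|\le\mathbb E[m_j\mid\mathcal A]$.

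Let $a_k=\sup|H|$ on $B(y,(1-2^{-k})u)\setminus\mathcal A$. Stop a random walk when it hits $\mathcal A$, is $2^{-k-k_0}u$ away from $\mathcal A$, or leaves the next box. For large $k_0$, Beurling's estimate gives
$$a_k\le\mathbb E[m_{k+k_0}\mid\mathcal A]+a_{k+1}/2.$$
Iterate down to the lattice scale, where $g$ itself obeys the same moment bound. Then apply Markov's inequality with $q=\log\xi$. ∎

Our *standard exploration* first reveals all positive clusters of $\partial V$. It then reveals the negative ones, in a fixed order of the boundary vertices. During the second stage the remaining boundary data are nonpositive.

Let $n_w^-$ count the negative clusters of $V\setminus\operatorname{int}B(w,\rho')$ joining $\partial V$ to $\partial B(w,\rho')$. Let $n_w$ count such clusters of either sign.

**Lemma 2.4.** (a) With overwhelming probability, at most $\xi^{o(1)}$ negative clusters join $\partial V$ to $B(x,\rho/2)$.

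(b) For $\rho/\xi\le\rho'\le\rho/100$, summing over $w\in\rho'\mathbb Z^2\cap B(x,\rho/3)$,
$$\sum_w\mathbb P(n_w^-\ge2)\le\xi^{o(1)},\qquad\sum_w\mathbb P(n_w^-\ge2,\ n_w\ge3)\le\xi^{o(1)}(\rho'/\rho)^{1/2}.$$

*Proof.* (a) Cover $\partial B(x,\rho/2)$ by $C\ell$ boxes of radius $\rho/\ell$, where $\ell=e^{\sqrt{\log\xi}}$. Once one cluster has reached such a box, Lemmas 2.2(c) and 2.3 bound the conditional probability of another by $(\log\xi)^C\ell^{-1/2}$. It is therefore overwhelmingly likely that no box is reached by more than $\log\xi$ clusters.

(b) We may assume that $\rho'/\rho\le\exp(-\log^{0.8}\xi)$, since otherwise the bounds are trivial. Put $a=\log^{0.4}\xi$. By iterating Lemma 2.1(b), it is overwhelmingly likely that $Y(w,u)\le a$ for some $u=\lambda^m\rho'$ with $m\le\log^{0.7}\xi$.

Two distinct negative arms exclude a negative circuit at this scale. Hence adding $a\phi_{w,2u}$ creates a positive circuit. The arms then belong to distinct clusters of the whole box $V$, and they still reach $B(w,4u)$. The Cameron–Martin cost is $e^{Ca^2}=\xi^{o(1)}$. It thus suffices to treat clusters of $V$ reaching $B(w,4u)$.

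Run the standard exploration until it finds the $j$-th negative cluster reaching $B(x,\rho/2)$. If this cluster reaches $B(w,4u)$, Lemma 2.2(c) bounds the probability of a second one by a constant times the flux of the remaining data into $B(w,Cu)$. By Lemma 2.3 these fluxes sum over $w$ to $\xi^{o(1)}$. Summing over $j$ and using (a) proves the first bound.

Given two negative clusters, a third has conditional probability at most $\xi^{o(1)}(\rho'/\rho)^{1/2}$, by Lemmas 2.2(c), 2.3 and Beurling's estimate. If the third cluster is positive, use the same argument after exploring all negative boundary clusters first. ∎

## 3 Block envelopes and the proof of Theorem 1.1

### 3.1 Interpolating between two scales

Let $L$ be the largest power of $2$ below $\xi^{1/100000}$. Put $\varepsilon=1/(L\xi)$ and $\Lambda=\log^2\xi$. For a dyadic scale $r$ and $R\in\{Lr/2,2Lr\}$, set
$$r_0=L^{-75}r,\qquad r_1=L^5r_0,\qquad R_1=LR,\qquad s=L^{1000}R_1.$$

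Points of $r_0\mathbb Z^2$ are *sites*. A *profile* takes values in $\varepsilon\mathbb Z$ at sites, changes by at most $\varepsilon$ between sites at distance $r_0$, and is bilinear in between. A *tent* with center $p$, radius $\rho$ and height $b\in\varepsilon\mathbb Z$ is the profile whose values at sites are
$$b-\varepsilon\lfloor L\Lambda\log_+(|x-p|/\rho)\rfloor.$$
*Fine* tents have radius $r$ and cost $e^{\xi b}$. *Coarse* tents have radius $R$ and cost $\theta e^{\xi b}$, where $\theta\ge1$. The *envelope* of a family of tents is its sitewise maximum.

Every envelope $f$ satisfies
$$|f(x)-f(y)|\le C\Lambda\xi^{-1}\log(2+|x-y|/r).\tag{3.1}$$
The *tail* of a tent is its part outside $B(p,2\rho)$. It can be dominated by tents of the same kind at a fraction $\xi^{-100}$ of the cost.

Let $A_1=\{|x|\le N/2+m\}$ and $A_2=\{|x|\ge N/\sqrt2-m\}$. The integer $m$ is independent of $h$. It is uniform on $[0,N/100]$ when we prove the lower bound on $Q$, and uniform on $[-N/50,-N/100]$ for the upper bound. In the first case the distance from $A_1$ to $A_2$ is at most $D_N$, and in the second it is at least $D_N$.

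A family of tents is *admissible* if some path from $A_1$ to $A_2$ lies in $\{h<f\}$, where $f$ is its envelope. Let $D$ be the least cost of an admissible family, and put $F_\theta^{r,R}=\xi^{-1}\log D$. Fix an optimal family, and let $\mu_\theta$ be the fraction of $D$ spent on coarse tents. Define
$$x_\theta=\log_+\frac1{\theta-1},\qquad e_\delta(\theta)=(1+x_\theta)\big(\mathbf 1_{\theta<1+\delta}+\delta\mathbf 1_{\theta<3}\big).$$

**Proposition 3.1.** For large $\xi$, all sufficiently large $r$ with $s\le N/\log^3N$, and $1+\xi^{-2}\le\theta\le L^3$,
$$\Big|\mathbb E\mu_\theta-\frac{4\log L}{\pi\xi}x_\theta\Big|\le C\frac{\log L}{\xi}e_\delta(\theta)+\xi^{-1-c}.$$

*Proof of Theorem 1.1.* Let $F^r$ be the functional that uses only fine tents. A coarse tent is dominated by fine tents of total cost $CL^2e^{\xi b}$, so $F^{r,R}_{L^3}=F^r$. Also $\theta\partial_\theta F_\theta^{r,R}=\mu_\theta/\xi$ almost everywhere. Since $\int_1^2x_\theta\,d\theta/\theta=\pi^2/12$, Proposition 3.1 gives
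$$\mathbb EF^r-\mathbb EF_1^{r,R}=\Big(\frac\pi3+O\big(\delta\log\tfrac1\delta\big)\Big)\frac{\log L}{\xi^2}.\tag{3.2}$$
Doubling the radius of a tent more than compensates for a change of mesh. Hence
$$F_1^{r,2Lr}\le F^{Lr}\le F_1^{r,Lr/2},$$
and (3.2) also holds for $\mathbb EF^r-\mathbb EF^{Lr}$.

Sum this over $r=r_*L^j\le N/\log^4N$, where $r_*$ is a large constant depending on $\xi$. At the smallest scale, $\xi F^r$ differs in mean by $O_\xi(\sqrt{\log N})$ from the logarithm of the LFPP distance between $A_1$ and $A_2$. The error comes from the maximal oscillation of $h$ on an edge.

At the largest scale, $F^r$ is within $O_\xi(\log\log N)$ of $\min_P\max_Ph$. This minimax has bounded mean by Lemma 2.1(a): boundedly many macroscopic high circuits block all crossings, and boundedly many low circuits contain one.

Finally, $\log D_N/\log N$ is uniformly integrable, being bounded by $C+\xi\max|h|/\log N$. Apply (1.1), and let $N\to\infty$, then $\xi\to\infty$, then $\delta\to0$. ∎

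### 3.2 The total influence of boxes

Let $D_\pm(z,u)$ be the value of $D$ when the field is set to $\pm\infty$ in the interior of $B(z,u)$. Put
$$I(z,u)=\xi^{-1}\log(D_+/D_-),$$
which is $\mathcal F_{z,u}$-measurable. Sums over $z$ run over $\frac s4\mathbb Z^2\cap B(0,0.8N)$.

**Lemma 3.2.** $\sum_z\mathbb E[I(z,4s)e^{O(z,4s)}]\le C$.

*Proof.* Write $F=\xi^{-1}\log D$ and $\phi=\phi_{z,2u}$, where $4s\le u\le N/(100\lambda)$. We claim that
$$I(z,u)\le F(h+K\phi)-F(h-K\phi)\quad\text{if }K\ge Y(z,u)+C\Lambda\xi^{-1}\log(u/r).\tag{3.3}$$

Suppose that a crossing in $\{h<f\}$ enters the box. It meets the circuit attaining $M^+$. By (3.1), $f>M^--K$ on the circuit attaining $M^-$. After subtracting $K\phi$ from the field, we can therefore reroute along the latter circuit, whatever the field is inside. If this circuit surrounds an endpoint of the crossing, it meets the corresponding $A_i$, so rerouting is still possible. Applying this observation to $h$ and to $h+K\phi$ proves (3.3).

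Raising the tents near $z$ by $1/\xi$ and covering the tails of the others also gives, for every field,
$$\sum_z\big[F(h+\xi^{-1}\phi)-F(h)\big]\le C\xi^{-1}(u/s)^2.\tag{3.4}$$

Put $u_j=4s\lambda^j$ and $S_j=\sum_z\mathbb E[I(z,u_j)e^{O(z,u_j)}]$. Fix a small constant $\eta>0$.

On $\{Y(z,u_j)\le\eta j\}$, apply (3.3) with $K\le2\eta j+C$. Split the difference into steps of size $1/\xi$, and shift each step back to $h$ by the Cameron–Martin formula. The density is at most $e^{CK^2}$ on this event, so (3.4) applies.

On the complementary event, use $I(z,u_j)\le I(z,u_{j+1})$ and Lemma 2.1(b). Altogether,
$$S_j\le C^{j+1}e^{C\eta^2j^2}+Ce^{-\eta j}S_{j+1}.$$
At the last available index, (3.3) and $F(h+\varepsilon)=F(h)+\varepsilon$ give $S_j\le C^{j+1}$. Therefore
$$S_0\le\sum_jC^{j+1}\exp\big(C\eta^2j^2-\eta j(j-1)/2\big),$$
which is bounded for small $\eta$. ∎

## 4 Proof of Proposition 3.1

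We work in one box at a time. We show that a coarse tent is useful only when it covers two bottlenecks in series at nearly the same height.

### 4.1 A local statement

Call $z$ *interior* if $B(z,4s)$ lies between $A_1$ and $A_2$. Increasing $m$ by $10s$ saves at least half the cost of the tents centered within $5s$ of $A_1\cup A_2$. Averaging over $m$ shows that their expected share of $D$ is at most $C\xi s\log N/N$. We may therefore ignore non-interior $z$.

Let $(\chi_z)$ be a partition of unity, with $\chi_z$ supported in $B(z,s/4)$ and $C/s$-Lipschitz. Fix an interior $z$ and $\tau>0$, condition on $\mathcal F_{z,4s}$, and put
$$V=B(z,s),\qquad J=D_+(z,4s)\wedge\tau-D_-(z,4s)\wedge\tau.$$
Let $\mathsf T$ be $\mathbf 1_{D<\tau}$ times the cost of the optimal tents, each weighted by $\chi_z$ at its center. Define $\mathsf C$ in the same way using only coarse tents.

On $\{D<\tau\}$, the tents centered in $B(z,2s)$ cost at most $2J$ in total. Indeed, when $B(z,4s)$ is free they can be replaced by covers of their tails. We may thus assume that $J>0$.

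Choose a *floor* $b_0\in\varepsilon\mathbb Z$ with $e^{\xi b_0}\asymp\xi^{-10}J$. From now on, heights are measured from $b_0$, and $g=h-b_0$. Put $t_*=12\xi^{-1}\log\xi$. A *blanket* of fine tents covering $B(z,2s)$ at height $0$ costs at most $\xi^{-9}J$.

Let $\mathrm{Far}$ be the event that $D<\tau$ and some optimal tent centered outside $B(z,2s)$ is positive somewhere on $B(z,3s/2)$. On $\{D<\tau\}\setminus\mathrm{Far}$, the optimal envelope is at most $t_*$ on the latter box.

**Proposition 4.1.** If $O(z,4s)\le\log^2\xi$, then conditionally on $\mathcal F_{z,4s}$,
$$\Big|\mathbb E\mathsf C-\frac{4\log L}{\pi\xi}x_\theta\mathbb E\mathsf T\Big|\le C\frac{\log L}\xi e_\delta(\theta)\mathbb E\mathsf T+\xi^{-2-c}J+\xi J\,\mathbb P(\mathrm{Far}).$$

*Proof of Proposition 3.1.* Integrate against $d\tau/\tau^2$, take expectations, and sum over $z$. This turns $\mathsf C$ into $\mu_\theta$ and $\mathsf T$ into $1$, up to the boundary error above. Moreover,
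$$\int_0^\infty J\tau^{-2}\,d\tau=\xi I(z,4s).$$
Lemma 3.2 therefore controls both the term $\xi^{-2-c}J$ and the contribution of $\{O(z,4s)>\log^2\xi\}$.

On $\mathrm{Far}$, some optimal tent with center $p\notin B(z,2s)$ satisfies $J\le C\xi^{10}(4R/|p-z|)^\Lambda\cdot\text{cost}$. Thus $\sum_zJ\mathbf 1_{\mathrm{Far}}\le\xi^{-100}D\mathbf 1_{D<\tau}$, and the last term is negligible. ∎

In the rest of this section we work off $\mathrm{Far}$.

### 4.2 Critical sites

We first specify the thresholds that will be used to locate bottlenecks. Partition the plane into squares of side $r_1$, using an independent uniform offset. For a square with center $w\in B(z,s/3)$, choose the following $[0,1]$-valued functions.

* The function $\phi$ is an inner or outer approximation of the indicator of the square. It has slope at most $CL/r_1$, and its transition zone lies at distance of order $r_1/L$ from the edges.
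* The function $\Phi$ approximates the indicator of $\{u_1\le|\cdot-w|\le u_2\}$. We use outer approximations for $(u_1,u_2)=(r,R)$ and $(R,5R)$, and an inner one for $(5r,R)$. The transition zones have widths comparable to $u_1$ and $u_2$, so $\|\Phi\|\le C$. We take $\Phi=0$ on $B(w,r/4)$.
* The cutoffs $\hat\phi,\hat\Phi$ equal $1$ near the supports of $\phi,\Phi$. They are supported in $B(w,2r_1)$ and $B(w,20R)\setminus B(w,r/8)$, respectively.

We let $\Phi$ and $\hat\Phi$ depend on $w$ only through the nearest point of $(r/64)\mathbb Z^2$. With $t=\xi^{-1}\log^{-2}\xi$, a *test* consists of the four functions
$$f_{ij}=a_1\hat\phi+a_2\hat\Phi+it\phi+jt\Phi,\qquad i,j\in\{0,1\}.$$
Here $a_1,a_2\in[0,t_*-t]$ are multiples of $t(1\pm1/\log\xi)$.

A *threshold* is a function $f^*\wedge u$, where $u$ is a profile with values in $[0,t_*]$ and $f^*$ is a test function or $+\infty$. On a box $B(x,4r_0)$ there are at most $L^{2+o(1)}t_*/\varepsilon$ different thresholds.

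A site $x\in B(z,5s/4)$ is *critical* if, for some threshold $f$, the sets
$$\{g<f\}\quad\text{and}\quad\{g<f-\varepsilon\phi_{x,r_0}\}$$
induce different connections between the boundary vertices of $B(x,4r_0)$ inside this box.

Lowering a profile by one step at a noncritical site does not change connections between points outside that box. Two profiles are both obtained from their maximum by such steps, always lowering a highest site at which they still differ from it. Consequently:

> **(∗)** For fixed $f^*$, changing the profile only at noncritical sites does not change connections between points away from those sites.

If $|H^{z,4s}(z)-b_0|>\log^3\xi$, then with overwhelming probability every site is surrounded by a circuit that is open for all thresholds or closed for all thresholds. There are then no critical sites, and Lemma 4.3 below makes Proposition 4.1 trivial. We may therefore assume that the boxes under consideration are tame.

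**Lemma 4.2.** Given $\mathcal F_{x,8r_0}$ with $B(x,8r_0)$ tame, $x$ is critical with probability at most $L^2\xi^{-1+o(1)}$.

*Proof.* Fix $f$. Let $\mathcal N$ count the clusters of $\{g<f\}$ in $\{2r_0\le|\cdot-x|\le4r_0\}$ that cross this annulus. Cover its middle square by boundedly many small boxes. Lemma 2.4(a) and a Cameron–Martin shift by $f$ show that $\mathcal N\le\xi^{o(1)}$ with overwhelming probability.

As $v$ varies in $g+v\phi_{x,r_0}$, the number $\mathcal N$ is fixed, and the partition of the boundary changes at most $\mathcal N$ times. The values of $v$ witnessing criticality for $f$ thus have measure at most $\varepsilon\mathcal N$. The Gaussian coordinate in direction $\phi_{x,r_0}$ has bounded density. Sum over $f$. ∎

Call sites *separated* if their distances are at least $16r_0$. By conditional independence, there are $k$ separated critical sites with probability at most $(L^{2200}/\xi)^k$, for $k\le3$. There are also at most $L^{2200}$ tests.

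In estimating $\mathsf C$, we may thus assume that all critical sites lie in at most two boxes of radius $16r_0$. In estimating $\mathsf T$, we may assume that they lie in one. We call these the *critical boxes*.

We discard two more events, using Lemmas 2.4(b) and 4.2.

1. For some $w$, the box $B(w,R_1/2)$ contains a critical site, while $n_w^-\ge2$ and $n_w\ge3$ for the annulus $V\setminus B(w,R_1)$. Lemma 2.4(b) supplies a factor $L^{-500+o(1)}$, and each separated critical site costs at most $L^{157}/\xi$. The probability is at most $L^{-100}\xi^{-k}$ when there are $k\in\{1,2\}$ such sites.

2. There are critical sites $x,y$ with $r/8\le|x-y|\le40R$, and two distinct negative clusters join $\partial V$ to $B(x,50R)$. Around each of $x,y$, at least two negative clusters cross the annulus with radii $4r_1$ and $r/32$, and around one of them at least three do.

For the second event, cover by boxes at scales $R$, $r$ and $r_1$, and condition successively on their exteriors. The outer arms contribute $\xi^{o(1)}$ in total. There are $CL^4$ pairs of boxes at scale $r$, and each contributes $L^{12}\xi^{-1+o(1)}$ per box. The third arm contributes $(r_1/r)^{1/2}=L^{-35}$. The probability is therefore at most $L^{-7}\xi^{-2+o(1)}$.

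### 4.3 Reduction to two switches

Call a cost *negligible* if it is at most $\xi^{-5}J$.

**Lemma 4.3.** Suppose that $D<\tau$, and let $\mathcal T$ be a family of optimal tents centered in $B(z,s/2)$. Suppose that $\mathcal T'$, together with the floor, dominates $\mathcal T$ at all critical sites. Then
$$\operatorname{cost}(\mathcal T)\le\operatorname{cost}(\mathcal T')+\xi^{-8}J.$$

*Proof.* Replace $\mathcal T$ by $\mathcal T'$, a blanket, and covers of the tails of $\mathcal T$. The new family is admissible by (∗). ∎

For each critical box, choose a tent that is highest on it. This tent can be replaced there by a fine tent of no greater height. Since $\theta-1\ge\xi^{-2}$, Lemma 4.3 shows that $\mathsf C$ is negligible unless all of the following hold:

* there are two critical boxes, at distance between $r$ and $5R$;
* one coarse tent is highest on both;
* $\theta<3$.

In that case the other tents have negligible cost.

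Suppose now that all critical sites lie in $B(w,21R)$. Call a tent *inner* if it is centered in $B(w,24R)$. For a partition $\Pi$ of $\partial V$, let $\Gamma(\Pi)$ be the minimum of $\tau$ and the optimal cost when the edges of $V$ are replaced by the wiring $\Pi$. It is $\mathcal F_{z,s}$-measurable.

For a family $\mathcal T$ of inner tents, let $\Pi(\mathcal T)$ be the partition induced by its envelope together with the floor. Adding a blanket gives
$$D\wedge\tau\le\Gamma(\Pi(\mathcal T))+\operatorname{cost}(\mathcal T)+\xi^{-8}J.\tag{4.1}$$
Conversely, if $D<\tau$ and $\mathcal T_*$ denotes the optimal inner tents, then
$$D\ge\Gamma(\Pi(\mathcal T_*))+\operatorname{cost}(\mathcal T_*)-\xi^{-8}J.\tag{4.2}$$
To see this, use (∗) to lower the optimal envelope on $V$ to that of $\mathcal T_*$ and the floor. The interpolation outside $V$ requires only distance $r_0t_*/\varepsilon$. Outside $V$, the remaining tents, a blanket and tail covers suffice.

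Thus non-negligible inner cost requires two distinct negative clusters joining $\partial V$ to $B(w,26R)$. After the first exclusion above, we are on the event
$$\mathcal E_w=\{n_w^-=n_w=2,\text{ and the two clusters are distinct in }V\}.$$
Number these clusters $1$ and $2$ in the order of the standard exploration. Write $\mathrm{Conn}(f)$ if they are connected in $\{g<f\}\cap V$.

Let $G_w\in[0,J]$ be the decrease of $\Gamma$ when the two clusters are wired together. It is determined by $\mathcal F_{z,s}$ and the *outer exploration*, which reveals all boundary clusters stopped at $B(w,R_1)$. Let $c_w$ be the least cost of inner tents that connect the two clusters.

By (4.1) and (4.2), the optimal inner tents either have negligible cost, or connect the clusters at cost
$$c_w+O(\xi^{-8}J)\le G_w+O(\xi^{-8}J).\tag{4.3}$$
If $c_w<G_w-\xi^{-7}J$, then $D<\tau$ and they do connect the clusters.

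Consider two critical boxes with centers $x,y$ at distance at least $r/8$. By (∗), in deciding $\mathrm{Conn}$ we may set the threshold to zero beyond distance $L^2r_0$ from these boxes. If $\mathrm{Conn}$ depends on the threshold near $x$, a connecting path produces two distinct negative arms around $x$. If it depends on both boxes, the second exclusion leaves exactly two arms around each.

Each box then acts as a switch that joins its two arms. Up to an error $C\varepsilon$, the switch is on precisely when the threshold at its center exceeds a certain level. If one switch suffices to connect, (4.3) shows that coarse tents have negligible cost.

Otherwise the switches form a *series pair*. The first joins cluster 1 to an intermediate cluster, and the second joins that cluster to cluster 2. Denote their levels by $\alpha_1,\alpha_2$, and put
$$M=\exp\big(\xi(b_0+\max(\alpha_1,\alpha_2))\big),\qquad x_*=\xi|\alpha_1-\alpha_2|.$$
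Comparing one coarse tent with two fine tents in (4.3) gives the following.

* Non-negligible coarse cost requires $x_*\le x_\theta+O(1/L)$. That cost is at least $(1-C/L)\theta M$ and at most $\min\{3M,G_w+\xi^{-7}J\}$. If $|x-y|\le R$, it equals $(1+O(1/L))\theta M$.
* Conversely, suppose that $1+\delta\le\theta\le2$, that $5r\le|x-y|\le R$, that $x_*\le x_\theta-\delta$, and that $\xi^{-4}J\le\theta M\le(1-\delta)G_w$. Then a coarse tent of cost $(1+O(1/L))\theta M$ is used.

With a single critical box, there is similarly one level $\alpha$, and $c_w=(1+O(1/L))e^{\xi(b_0+\alpha)}$.

### 4.4 Completion of the proof

For a test at $w$, define two events.

* $\mathcal S_w^1$: we have $a_2=0$, the events $\mathcal E_w$ and $\mathrm{Conn}(f_{10})$ hold, and $\mathrm{Conn}(f_{00})$ fails.
* $\mathcal S_w^2$: the events $\mathcal E_w$ and $\mathrm{Conn}(f_{11})$ hold, and $\mathrm{Conn}(f_{01})$ fails. In addition, if $A$ is cluster 1 in $\{g<f_{01}\}$, no path in $\{g<f_{10}\}\setminus A$ joins $\partial A\cap\{\phi>0\}$ to cluster 2.

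**Lemma 4.4.** Outside the discarded events, $\mathcal S_w^2$ implies that there is a series pair whose first switch is within $L^2r_0$ of $\operatorname{supp}\phi$, whose second switch is within $L^2r_0$ of $\operatorname{supp}\Phi$, and for which $\alpha_i\in[a_i-C\varepsilon,a_i+t+C\varepsilon]$.

Conversely, on $\mathcal E_w$, a series pair implies $\mathcal S_w^2$ if $\phi=1$ and $\Phi=1$ on the respective neighborhoods of its switches and $\alpha_i\in[a_i+C\varepsilon,a_i+t-C\varepsilon]$.

*Proof.* Suppose that $\mathcal S_w^2$ holds. If a path realized $\mathrm{Conn}(f_{10})$, then at its last exit from $A$ we would have $f_{01}=g<f_{10}$, and so $\phi>0$. Hence $\mathrm{Conn}(f_{10})$ fails. Both increments are therefore needed, which gives a series pair with the stated levels.

If the switch near $\operatorname{supp}\phi$ were the second one, the intermediate cluster would belong to $A$. There would then be a path from $A$ to cluster 2 in $\{g<f_{10}\}$, and the same last-exit argument excludes this.

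For the converse, only the last condition in $\mathcal S_w^2$ needs proof. A path violating it would cross the annulus around the first switch, where $f_{10}=0$. It would therefore use one of the two arms there. Both arms are connected to cluster 1 under $f_{10}$, whereas $\mathrm{Conn}(f_{10})$ fails. ∎

In the same way, $\mathcal S_w^1$ locates a single critical box and its level.

On $\mathcal E_w$, perform the outer exploration and then explore all of cluster 1. The remaining domain $\Omega_w$ has boundary data $-U_w\le0$, supported on the tips of cluster 2 on $\partial B(w,R_1)$. We also write $U_w$ for the harmonic extension. Let $X_w$ be the flux $\langle\mathbf 1_{\text{square }w},U_w\rangle$.

**Proposition 4.5.** Let $\Psi_w\in[0,1]$ be determined by $\mathcal F_{z,s}$ and the outer exploration, and put $\mathcal P(\Psi)=\sum_w\mathbb E[2\Psi_wX_w;\mathcal E_w]$. Then $\mathcal P(\Psi)\le\xi^{o(1)}$. For every choice of $a_1,a_2$ and of inner or outer approximations,
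$$\sum_w\mathbb E[\Psi_w;\mathcal S_w^1]=t\mathcal P(\Psi)(1+O(\delta))+O(\xi^{-1-c}),$$
$$\sum_w\mathbb E[\Psi_w;\mathcal S_w^2]=\frac2\pi t^2\mathcal P(\Psi)\Big(\log\frac{u_2}{u_1}+O(\delta\log L)\Big)+O(\xi^{-2-c}).$$

*Proof of Proposition 4.1.* Sum over the intervals and squares of levels defined by the tests. Use overlapping ones and outer approximations for upper bounds, and disjoint ones and inner approximations for lower bounds. There are only $(\log\xi)^C$ of them, and their side length $t$ is $o(1/\xi)$ but much larger than $\varepsilon$. We may evaluate $\chi_z$ at $w$, with error $O(R/s)$.

Write $\mathcal G=\mathcal P(\chi_z(w)G_w)$, extending $\mathcal P$ linearly. We have $\int M\mathbf 1_{M<G}\,d\alpha=G/\xi$ for $M=e^{\xi(b_0+\alpha)}$. Hence
$$\mathbb E\mathsf T=(1+O(\delta))\xi^{-1}\mathcal G+O(\xi^{-1-c}J).$$
For a series pair,
$$\iint\theta M\,\mathbf 1_{\theta M<G}\,\mathbf 1_{x_*<x_\theta}\,d\alpha_1d\alpha_2=\frac{2x_\theta G}{\xi^2}.$$
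Restricting to levels above the floor changes these integrals negligibly. The distances in $(R,5R)$ contribute only to the error, since their value of $\log(u_2/u_1)$ is bounded. Section 4.3, Lemma 4.4 and Proposition 4.5 therefore give
$$\mathbb E\mathsf C=\frac{4\log L}{\pi\xi^2}\big(x_\theta+O(e_\delta(\theta))\big)\mathcal G+O(\xi^{-2-c}J).$$
The two estimates prove the proposition off $\mathrm{Far}$. On $\mathrm{Far}$, all the sums involved are at most $\xi J$. ∎

## 5 The intensity of series pairs

This section proves Proposition 4.5, conditionally on $\mathcal F_{z,s}$ with $V$ tame. We express the probabilities as fluxes, compute the fluxes in conformal coordinates, and then convert conformal scales to Euclidean ones.

### 5.1 Reduction to a flux

Stop the standard exploration at the $j$-th negative cluster reaching $B(z,s/2)$. Denote the remaining domain by $\Omega_j$ and its boundary data by $-U_j$. By Lemma 2.4(a), we need only $j\le\xi^{o(1)}$.

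If cluster 1 is this $j$-th cluster, then $\Omega_w$ is obtained by exploring further negative clusters. Thus $\Omega_w$ and $\Omega_j$ agree inside $B(w,R_1)$. The martingale property and Lemma 2.3 give, for $x\in B(z,s/2)$,
$$\mathbb E[U_w(x);\mathcal E_w,\text{ cluster 1 is the }j\text{-th}\mid\Omega_j,U_j]\le U_j(x)\le\xi^{o(1)}\omega_j(x).\tag{5.1}$$
Here $\omega_j(x)$ is the probability that a walk from $x$ reaches $\partial B(z,3s/4)$ in $\Omega_j$.

It follows that $\sum_w\mathbb E[X_w;\mathcal E_w]\le\xi^{o(1)}$. Averaging over the offset of the squares also shows that replacing $X_w$ by $X=\langle\phi,U_w\rangle$ has total cost at most $L^{-1}\xi^{o(1)}$. By Lemma 2.3, we may assume that $U_w\le(\log\xi)^C$ on $B(w,0.9R_1)$.

If $\|\psi\|\le\xi^{-1/2}$, the Cameron–Martin formula shows that adding $\psi$ changes any probability $p$ by at most
$$C\|\psi\|\sqrt{\log\xi}\,p+\xi^{-100}.\tag{5.2}$$
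Apply this, given the outer exploration, to shift $f_{00}$ to zero for $\mathcal S_w^1$, or $f_{01}$ to zero for $\mathcal S_w^2$. Then condition on $(\Omega_w,U_w)$, and use (5.2) again to replace $t\phi$ by its harmonic extension. These operations have relative error $o(1)$.

By Lemma 2.2(a), the conditional probability of $\mathcal S_w^1$ is now $1-e^{-2tX}$. This proves the first formula of Proposition 4.5.

The event $\mathcal S_w^2$ says that this connection exists, but is destroyed by adding $t\Phi$. Write its probability as the difference of the two connection probabilities. In the second, replace $t\Phi$ by its harmonic extension. Since $\|\Phi\|\le C$, the error is $O(t^2X\sqrt{\log\xi})$.

Now explore the positive clusters $K$ of the boundary data $t\Phi$. Let $X_K$ be the part of the flux $X$ carried by excursions avoiding $K$. By Lemma 2.2(b), we may sample $K$ with all other boundary data equal to zero, at a total variation cost of $tL^{-1/2}\xi^{o(1)}$. Lemma 2.2(a) then shows that the conditional probability of $\mathcal S_w^2$ is
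$$2t(1+o(1))(X-\mathbb E_KX_K)+O\big(t^2X\sqrt{\log\xi}\big).$$
It remains to prove, for all sufficiently large $r$, that
$$\sum_w\mathbb E\Big[\Big(\Big|X-\mathbb E_KX_K-\frac{2t}\pi X\log\frac{u_2}{u_1}\Big|-C\delta tX\log L\Big)_+;\mathcal E_w\Big]\le\xi^{-1-c}.\tag{5.3}$$

Fix $\xi$ and consider any sequence with $r\to\infty$, rescaling lengths by $r$. There are boundedly many indices $w$ and $j$. Along a subsequence, the offset, the events $\mathcal E_w$, the complements of $\Omega_w,\Omega_j$ and the harmonic functions $U_w$ converge jointly in law. The limiting domains have simply connected components, and (5.1) passes to the limit.

The invariance principle and Beurling's estimate give convergence of harmonic measures and of excursion masses between disjoint arcs. They also give convergence of fluxes, which can be written as $X=-(U_w,\phi)_\nabla$. It suffices to verify (5.3) in every such limit, with a slightly better exponent.

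### 5.2 The computation in conformal coordinates

In the limit, $X$ is the total mass of a measure $\nu_w$ on Brownian excursions in $\Omega_w$. These are weighted by $\phi$ at their starting point $y$, and transformed by $U_w$. They end at a prime end $v$ outside $B(w,R_1/2)$.

Let $f$ map the half-plane conformally onto the relevant component, with $0\mapsto y$ and $\infty\mapsto v$. Define
$$\mathcal L(y,v)=\int_{\mathbb R}\Phi(f(x))\frac{dx}{|x|}.$$

**Lemma 5.1.** Every limit point of $X-\mathbb E_KX_K$ equals
$$\int\Big[1-e^{-t\mathcal L/\pi}+O\big(t^2(1+\mathcal L)\wedge1\big)\Big]\,d\nu_w+O(tL^{-1/2}X).$$

*Proof.* By Lemma 2.2(c), the set $K$ stays in $B(w,R_1/4)\setminus B(w,2r_1)$ except with probability $O(tL^{-1/2})$. Pass to a further subsequence on which $K$ converges in law. On this event $X_K$ converges to the mass of excursions avoiding the limit of $K$. So we fix $(y,v)$ and compute the probability that the excursion from $y$ to $v$ avoids $K$.

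Write $\mathcal L=\mathcal L_-+\mathcal L_+$ according to the sign of $x$, and similarly split the data into $\Phi_-$ and $\Phi_+$. To make this split on the lattice, follow a curve from $y$ to $v$ and join its nearly terminal points to the boundary. Its end portions are away from $\operatorname{supp}\Phi$. The excursions from $\operatorname{supp}\Phi$ meeting these portions have bounded mass, so
$$\limsup\langle\Phi_-,\Phi_+\rangle\le C(1+\mathcal L).$$

First explore the clusters $K_-$ of the data $t\Phi_-$. By Lemma 2.2(b), ignoring $t\Phi_+$ costs $O(t^2(1+\mathcal L))$.

Let $\varphi$ remove the limiting hull, with $\varphi(0)=0$ and $\varphi(x)\sim x$ at infinity. The excursion avoids the hull with probability $q=\varphi'(0)$ [V]. Moreover,
$$2\pi^2\Delta_{K_-}(\mathbf 1_{(0,\infty)})=\iint_{(0,\infty)^2}\Big(\frac1{(x-x')^2}-\frac{\varphi'(x)\varphi'(x')}{(\varphi(x)-\varphi(x'))^2}\Big)dx\,dx'=\log\frac1q.$$
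Indeed, the integrand is $-\partial_x\partial_{x'}\log\frac{\varphi(x)-\varphi(x')}{x-x'}$. Hulls accumulating at an endpoint are covered by monotone limits.

Apply Lemma 2.2(b) on the lattice with $u=2\pi\mathbf 1_I$, where $I$ approximates a compact subinterval of $(0,\infty)$. Pass to the scaling limit, and then let $I$ increase. This gives
$$\mathbb Eq=\exp\big(-\langle t\Phi_-,2\pi\mathbf 1_{(0,\infty)}\rangle\big)=e^{-t\mathcal L_-/\pi}.$$

Next explore the clusters of $t\Phi_+$ in the complement of $K_-$. The same argument gives a conditional avoidance probability $e^{-t\mathcal L_+'/\pi}$. Here $\mathcal L_+'/(2\pi^2)$ is the mass of excursions from $\Phi_+$ to the left boundary together with $K_-$. The additional excursions would otherwise have returned to the right boundary, so
$$\mathcal L_+\le\mathcal L_+'\le\mathcal L_++\log(1/q).$$
Since $q\log(1/q)\le1-q$, the total avoidance probability is $e^{-t\mathcal L/\pi}+O(t^2(1+\mathcal L))$. ∎

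### 5.3 From conformal to Euclidean scales

Together with Lemma 5.1, the next lemma proves (5.3).

**Lemma 5.2.** In the limit,
$$\sum_w\mathbb E\int(\log\xi+\mathcal L\wedge\xi^2)\,\mathbf 1\Big\{\Big|\mathcal L-2\log\frac{u_2}{u_1}\Big|>C\delta\log L\Big\}\,d\nu_w\le\xi^{-c}.$$

*Proof.* **Step 1: a local version of $\mathcal L$.** Consider a path $\gamma$ from $y$ to a point outside $B(w,21R)$. Let $\mathcal L(\gamma)$ be $2\pi^2$ times the mass of excursions of diameter less than $R$ that have odd intersection parity with $\gamma$, weighted by $\Phi$ at their starting point. This quantity is the same in $\Omega_w$ and $\Omega_j$.

Excursions from $\operatorname{supp}\Phi$ of diameter at least $R$ have bounded mass. Hence $\mathcal L(y,v)=\mathcal L(\gamma)+O(1)$, where $\gamma$ is the $\nu_w$-path stopped on reaching $\partial B(w,R_1/2)$ after its last visit to $B(w,21R)$.

A *return* is a visit to $B(w,21R)$ after reaching $\partial B(w,R_1/2)$. Decompose according to the number $k$ of returns. By Beurling's estimate, we may discard $k>\log^2\xi$.

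For each remaining $k$, inequality (5.1) bounds the expected measure of the stopped paths by $\xi^{o(1)}$ times the excursion measure in $\Omega_j$ of paths that subsequently reach $\partial B(z,3s/4)$. Apart from an overwhelmingly small mass, such a continuation visits a point outside $B(z,s/2)$ at distance at least $s/\log^2\xi$ from the boundary.

We now use time reversal and Harnack's inequality. They reduce the problem to Brownian motion started from one of $(\log\xi)^C$ such points $p$, and killed at a boundary point $y\in\operatorname{supp}\phi$. Note that the functions $\phi$ have bounded overlap. It suffices to show the following for the reversed path.

* With overwhelming probability, all its relevant initial segments have $\mathcal L(\gamma)\le(\log\xi)^C$.
* Except with probability $\xi^{-c}$, it has no return and $\mathcal L(\gamma)=2\log(u_2/u_1)+O(\delta\log L)$.

**Step 2: the crude bound and returns.** Let $\tilde f$ map the unit disc onto the component of $\Omega_j$ containing $p$, with $\tilde f(0)=p$. The area bound gives
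$$\int(1-\rho)^2|\tilde f'(\rho e^{i\vartheta})|^2\,d\vartheta\le Cs^2(1-\rho).$$
Take $1-\rho=e^{-\log^2\xi}$. By Koebe's theorem and Beurling's estimate, it is overwhelmingly likely that the motion stays within $r_1$ of its endpoint after reaching this circle.

The rest of the path lies in a hyperbolic ball of radius $C\log^2\xi$. Excursions separating two points at hyperbolic distance $d$ have mass at most $C(1+d)$. Those from $\operatorname{supp}\Phi$ that reach $B(y,r_1)$ have bounded mass. This proves the first assertion.

A return forces the motion to travel distance $R_1/4$ after first coming within $CR$ of the boundary. This has probability at most $C(R/R_1)^{1/2}=CL^{-1/2}$.

**Step 3: the typical value.** In the absence of returns, normalize a half-plane map by $f(0)=y$ and $f(i)=p$. The path is homotopic to the image of $[0,i]$, and so
$$\mathcal L(\gamma)=\int_{-1}^1\Phi(f(x))\frac{dx}{|x|}+O(1).$$

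Makarov's moment inequality [P, Chapter 8] implies that, for univalent $\tilde f$ and $\rho\ge1/2$,
$$\operatorname{Leb}\big\{\vartheta:\big|\log|\tilde f'(\rho e^{i\vartheta})/\tilde f'(0)|\big|>a\big\}\le C\exp\Big(-\frac{ca^2}{\log(1/(1-\rho))}\Big).$$
Take a union bound over dyadic $d$. Outside harmonic measure $\xi^{-c}$, we obtain
$$\big|\log(|f'(id)|/s)\big|\le\delta\log L+\tfrac12\log_+\frac1{\xi d}\qquad(0<d\le1).$$
For $d\ge1/\xi$, Koebe's theorem and integration now give
$$\operatorname{dist}(f(id),\partial\Omega_j)\ge cL^{-\delta}ds,\qquad|f(id)-y|\le CL^\delta ds.$$
For smaller $d$, the second bound becomes $CL^\delta s\sqrt{d/\xi}$.

On $\{d\le|x|\le2d\}$, the measure $dx/|x|$ is comparable to harmonic measure from $id$. Beurling's estimate therefore shows that, for $d\ge1/\xi$ and $\kappa>1$, all but a fraction $C\kappa^{-1/2}$ of these $x$ satisfy
$$\kappa^{-1}L^{-\delta}ds\le|f(x)-y|\le\kappa L^\delta ds.$$
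The scales $d<1/\xi$ contribute $O(1)$ in total, by the same estimate.

Consequently, the dyadic intervals with $ds$ between $u_1L^{2\delta}$ and $u_2L^{-2\delta}$ each contribute $2\log2$ to the integral, up to summable errors. Those with $ds$ outside $[u_1L^{-2\delta},u_2L^{2\delta}]$ contribute $O(1)$ in total. There are $O(\delta\log L)$ other intervals. Thus $\mathcal L(\gamma)=2\log(u_2/u_1)+O(\delta\log L)$, as required. ∎

This proves Proposition 4.5 and completes the proof of Theorem 1.1.
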